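\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question*}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\mcN}{\mathcal N}
\newcommand{\mcW}{\mathcal W}
\DeclareMathOperator{\Clopen}{Clopen}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\supp}{supp}

\title{Invariant measures and orbit equivalence without minimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two homeomorphisms of the Cantor space without discrete orbits are orbit equivalent if and only if some homeomorphism matches their invariant measures, infinite ones included. This extends the classification theorem of Giordano, Putnam and Skau from minimal systems to all aperiodic systems in which every point is recurrent. It follows that orbit equivalence of these systems is classifiable by countable structures.
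\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the classification of homeomorphisms of the Cantor space up to orbit equivalence, and with the complexity of that classification. Both are well understood for minimal homeomorphisms. Our aim is to do without minimality.

Let $X$ be a Cantor space and $\varphi,\psi\in\Homeo(X)$. An \emph{orbit equivalence} from $\varphi$ to $\psi$ is a homeomorphism of $X$ that maps every $\varphi$-orbit onto a $\psi$-orbit. Write $K_\varphi$ for the set of $\varphi$-invariant Borel probability measures. The central result of the subject is the following.

\begin{theorem*}[Giordano--Putnam--Skau \cite{GPS95}]
Two minimal homeomorphisms $\varphi,\psi$ of $X$ are orbit equivalent if and only if $g_*K_\varphi=K_\psi$ for some $g\in\Homeo(X)$.
\end{theorem*}

Other proofs were found by Putnam \cite{Put}, Hamachi--Keane--Yuasa \cite{HKY} and Melleray--Robert \cite{MR}. The theorem shows that countable structures suffice as invariants, and Melleray proved that nothing simpler will do. Denote by $E_{S_\infty}$ the universal orbit equivalence relation of the infinite symmetric group.

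\begin{theorem*}[Melleray \cite{Mel}]
Orbit equivalence of minimal homeomorphisms of $X$, and already that of Toeplitz subshifts, is Borel bireducible with $E_{S_\infty}$.
\end{theorem*}

Gao, Li and Sun \cite{GLS} have since studied the same relation on smaller classes of minimal systems, and the complexity of conjugacy of minimal systems has been determined as well \cite{DKKKG,DDSWY}. Much less is known when there are proper closed invariant sets. Danilenko \cite{Dan} and Matui \cite{Mat} treated minimal homeomorphisms of the locally compact Cantor space, and Herstedt \cite{Her} classified a class of fiberwise essentially minimal systems up to strong orbit equivalence. We know of no classification up to orbit equivalence that allows a general lattice of invariant sets.

Probability measures cannot be enough for this, since they may all live on a nowhere dense set (Example \ref{ex:infinite}). We therefore consider all $\varphi$-invariant Borel measures, finite or not, and denote by $M_\varphi$ the set of their restrictions to the clopen sets. We say that $\varphi$ \emph{has no discrete orbit} if each neighborhood of each point $x$ contains infinitely many points of the orbit of $x$. In other words, $\varphi$ is aperiodic and every point is forward or backward recurrent. Our main result is the following.

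\begin{theorem*}
Let $\varphi,\psi$ be homeomorphisms of $X$ with no discrete orbit. Then $\varphi$ and $\psi$ are orbit equivalent if and only if $g_*M_\varphi=M_\psi$ for some $g\in\Homeo(X)$.
\end{theorem*}

Nothing is assumed about the lattice of closed invariant sets. The theorem applies to every union of infinite minimal sets. It also applies to the Vershik map of every ordered Bratteli diagram, simple or not, that has unique minimal and maximal paths and no entry equal to $1$ in its incidence matrices. The hypothesis is the dynamical counterpart of nowhere scatteredness for C$^*$-algebras \cite{TV}. In the first family of examples infinite measures are not needed.

\begin{corollary*}
The theorem of Giordano, Putnam and Skau holds, word for word, for homeomorphisms all of whose orbit closures are infinite minimal sets.
\end{corollary*}

We also obtain an extension of Melleray's theorem.

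\begin{corollary*}
Orbit equivalence of homeomorphisms with no discrete orbit is classifiable by countable structures. On any Borel set of such homeomorphisms that contains the minimal ones, it is Borel bireducible with $E_{S_\infty}$.
\end{corollary*}

We do not obtain a classification of all homeomorphisms. Systems with a periodic or wandering point in some subsystem, such as shifts of finite type, are not covered, and we do not know whether the theorem holds for them.

Let us say a word about the proof. In the minimal case, the arguments of \cite{Put,MR} pass to an AF relation whose dimension group has no infinitesimals, and return to the given system by an absorption theorem in the style of \cite{GPS04}. Without minimality the first step is impossible. A nonempty clopen set $V$ may be so small that $X$ and $X\setminus V$ agree under every invariant measure, and no dimension group identifies these two sets. So we keep the infinitesimal discrepancies between the two systems, and push each of them towards a closed set, as in Hilbert's hotel. Shrinking a remainder in this way is an idea of Glasner and Weiss \cite{GW}. The difficulty is that infinitely many discrepancies must be pushed at once, and that the later ones interfere with the earlier ones. The new device is to plant, in the region where a discrepancy is absorbed, exact copies of the pieces it is made of, including pieces whose own discrepancy is still unresolved. The argument is elementary and uses neither K-theory nor an absorption theorem. In particular it gives another proof of the minimal case.

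Section \ref{s:background} collects basic facts on invariant measures and AF relations. Section \ref{s:AF}, the core of the paper, proves a relative classification theorem for AF relations. Section \ref{s:homeo} deduces the main theorem from it, and Section \ref{s:borel} turns to Borel complexity.

\section{Background}\label{s:background}

\subsection{Notations and first definitions}
We fix a Cantor space $X$ with a compatible metric. A \emph{content} is a finitely additive map $\mu\colon\Clopen(X)\to[0,\infty]$ with $\mu(\emptyset)=0$. We write $\mu(f)$ for the integral of $f\in C(X,\N)$, or of $f\in C(X,\Z)$ if $\mu(\supp f)<\infty$.

\begin{lemma}\label{l:contents}
The set $M_\varphi$ is the set of all $\varphi$-invariant contents. If $h$ is an orbit equivalence from $\varphi$ to $\psi$, then $h_*M_\varphi=M_\psi$.
\end{lemma}

\begin{proof}
Let $\mu$ be an invariant content and $O$ the union of all clopen sets of finite content. Then $O$ is open and invariant, and $\mu$ defines an invariant Radon measure on $O$. Giving infinite mass to each Borel set that is not contained in $O$, we get an invariant Borel measure extending $\mu$.

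If $h$ is an orbit equivalence, then $h^{-1}\psi h$ agrees with a power of $\varphi$ on each piece of a countable Borel partition. Hence it preserves every $\varphi$-invariant Borel measure. This gives one inclusion, and the other follows by symmetry.
\end{proof}

Given an open set $O$, consider the content equal to $0$ on the clopen sets contained in $O$, and to $\infty$ on the others. It is invariant exactly when $O$ is. Thus the invariant contents determine the open invariant sets. The same holds for the relations that we consider next.

\subsection{AF relations and comparison}
An equivalence relation on $X$ is \emph{elementary} if there are a finite clopen partition $(A_{i,j})$ and homeomorphisms $f_{i,j}\colon A_{i,0}\to A_{i,j}$, with $f_{i,0}$ the identity, such that its classes are the sets $\{f_{i,j}(x)\}_j$ for $x\in A_{i,0}$. An \emph{AF relation} $R$ is the union of an increasing sequence $(R_n)$ of elementary relations. The sequence is part of the data. For $f\in C(X,\Z)$ we set
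\[ S_nf(x)=\sum_{y\mathrel{R_n}x}f(y), \]
and we denote by $[f]$ the $R$-saturation of $\supp f$, which is an open set. We identify clopen sets with their indicator functions.

A content $\mu$ is \emph{$R$-invariant} if $\mu(f)=\mu(g)$ whenever $f,g\in C(X,\N)$ satisfy $S_nf=S_ng$ for some $n$. The set of these contents is $M_R$. When a clopen transversal $Y$ of $R_n$ has been chosen, we write $\bar f=1_Y\cdot S_nf$. Since $S_n\bar f=S_nf$, we have $\mu(\bar f)=\mu(f)$ for $\mu\in M_R$. In particular, inequalities between $S_n$-sums pass to invariant contents. The next lemma contains a standard converse.

\begin{lemma}\label{l:comparison}
Let $R$ be an AF relation with no discrete class. Let $g\in C(X,\N)$ and $f\in C(X,\Z)$, with $\supp f\subseteq[g]$.
\begin{enumerate}
\item There is a constant $C$ such that $S_n|f|\le C\,S_ng$ for all large $n$.
\item For every $k$ and all large $n$, the nonzero values of $S_ng$ are at least $k$.
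\item Let $c\ge0$, and assume that $\mu(f)\le c\,\mu(g)$ for all $\mu\in M_R$ with $\mu(g)<\infty$. Then, for every $\varepsilon>0$, we have $S_nf\le(c+\varepsilon)S_ng$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By compactness, $\supp f$ lies in the $R_m$-saturation of $\supp g$ for some $m$. So the inequality holds at level $m$ for some $C$, and then at all later levels.

(2) The points of $\supp g$ whose $R_n$-class has at least $k$ points in $\supp g$ form a clopen set. These sets increase with $n$ and cover $\supp g$.

(3) Otherwise there are points $x_n$ with $S_nf(x_n)>(c+\varepsilon)S_ng(x_n)$ for infinitely many $n$. By (1), $S_ng(x_n)>0$ when such an $n$ is large. Let $\mu(A)$ be the limit of $S_n1_A(x_n)/S_ng(x_n)$ along a nonprincipal ultrafilter on these indices. Then $\mu\in M_R$, $\mu(g)=1$ and $\mu(f)\ge c+\varepsilon$, a contradiction.
\end{proof}

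A \emph{block} is a finite disjoint union $A$ of copies of clopen subsets of $X$. It comes with a projection $\pi\colon A\to X$, and with a multiplicity function $1_A(x)=|\pi^{-1}(x)|$. An \emph{$R$-map of level $n$} is a homeomorphism $f$ between two blocks such that $\pi(x)\mathrel{R_n}\pi(f(x))$ for all $x$. Such a map from $A$ onto $B$ exists exactly when $S_n1_A=S_n1_B$. One from $A$ onto a clopen subset of $B$ exists exactly when $S_n1_A\le S_n1_B$.

Finally, let $L$ be a closed set that meets each $R$-class at most once. By compactness, for each $n$ there is a clopen $W\supseteq L$ that meets each $R_n$-class at most once. Any such $W$ extends to a clopen transversal of $R_n$.

\section{Orbit equivalence of AF relations}\label{s:AF}

This section is devoted to the following result.

\begin{theorem}\label{t:AF}
Let $R,R'$ be AF relations on $X$ with no discrete class, such that $M_R=M_{R'}$. Let $L$ be a closed, possibly empty, set that meets each $R$-class and each $R'$-class at most once. Then there is $h\in\Homeo(X)$ that fixes $L$ pointwise and satisfies
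\[ \forall x,y\in X\qquad x\mathrel{R}y\iff h(x)\mathrel{R'}h(y). \]
\end{theorem}

We fix $R$, $R'$ and $L$, and write $M=M_R$. The two relations have the same open invariant sets, so the notation $[f]$ is unambiguous. The sums along $R'_n$ are denoted by $S'_n$.

For an open invariant set $O$, let $\mcN(O)$ be the group generated by the functions $f\in C(X,\Z)$ that are supported in $O$ and satisfy $S_nf=0$ or $S'_nf=0$ for some $n$. These are the discrepancies that we have to absorb. We need two properties:
\begin{gather}
\mcN(O_1\cup O_2)=\mcN(O_1)+\mcN(O_2);\label{e:local}\\
\text{if $f\in\mcN([g])$ and $\varepsilon>0$, then $|S_nf|\le\varepsilon S_ng$ for all large $n$.}\label{e:small}
\end{gather}
For \eqref{e:local}, given $f$ with $S_nf=0$, cut the $R_n$-saturation of $\supp f$ into $R_n$-invariant clopen sets, each contained in $O_1$ or $O_2$; argue likewise for $R'$. For \eqref{e:small}, where $g\in C(X,\N)$, note that every $\mu\in M$ with $\mu(g)<\infty$ vanishes on $\mcN([g])$, and apply Lemma \ref{l:comparison}(3) to $\pm f$.

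\subsection{Schemes}
We are going to cut $X$ in two ways, once using $R$ and once using $R'$, while matching the pieces. A matched piece is recorded as a \emph{pair} $p$, which is a symbol equipped with two nonempty blocks $A_p$ and $A'_p$. Distinct pairs may have the same blocks.

A \emph{list} $y$ is a finite sum of pairs, with repetitions allowed. Its blocks $A_y$, $A'_y$ are the disjoint unions of those of its terms. We put $t(y)=1_{A_y}$ and $t'(y)=1_{A'_y}$, and extend $t,t'$ linearly to integer combinations $\delta$ of pairs. The lists $\delta^+$, $\delta^-$ and $|\delta|=\delta^++\delta^-$, as well as inequalities between lists, are defined coefficientwise. We write $[y]=[t(y)]$, and say that $\delta$ \emph{lies over} $O$ if $[p]\subseteq O$ for every pair $p$ occurring in $\delta$.

\begin{defn}
We use two kinds of pairs. A \emph{simple} pair has $A_p=A'_p=B$ for a clopen set $B\subseteq X$, and is denoted by $B$. A \emph{compound} pair $G=(z;P,N)$ is given by three lists of previously defined pairs, with $z\ne0$, such that
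\begin{equation}\label{e:compound}
P\text{ and }N\text{ lie over }[z],\qquad t(P)-t(N)\in\mcN([z]).
\end{equation}
Its blocks are $A_G=A_z\sqcup A_P$ and $A'_G=A'_z\sqcup A'_N$. We call $z$ the \emph{main part} of $G$.
\end{defn}

So a compound pair is a copy of $z$ with a surplus $P$ on one side and a surplus $N$ on the other. By induction, every list $y$ satisfies
\begin{equation}\label{e:sym}
[t'(y)]=[y]\qquad\text{and}\qquad t(y)-t'(y)\in\mcN([y]).
\end{equation}
Hence $\mu(t(y))=\mu(t'(y))$ for all $\mu\in M$, and we denote this number by $\mu(y)$. It also follows that \eqref{e:compound} is symmetric in $R$ and $R'$. Empty sets are omitted from lists without further mention.

A \emph{decomposition} of a pair $p$ consists of a list $y$, an $R$-map $A_p\to A_y$ and an $R'$-map $A'_p\to A'_y$. A \emph{scheme} is a finite set of pairs, some of which have been given a decomposition. The others are its \emph{leaves}. A pair will only ever be decomposed into pairs that are leaves at that moment. So, by following the decompositions, every list $y$ \emph{expands} into a list of leaves. The expansion comes with an $R$-map and an $R'$-map, and hence with matching clopen partitions of $A_y$ and $A'_y$ into \emph{pieces}.

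Expansion is linear and positive. It preserves $[y]$, and it preserves $t(y)$ modulo $\mcN([y])$. In particular it preserves \eqref{e:compound}, and every inequality of the form $z\ge2|\delta|$. Unless the distinction matters, we identify a list or a combination with its current expansion.

A compound leaf $(z;P,N)$ \emph{depends} on the leaves occurring in $z$, $P$ or $N$, and on everything these depend on. In our schemes no leaf will depend on itself. A set of leaves is \emph{hereditary} if it contains all leaves on which its elements depend.

Given a pair $p$, expand it, replace each compound leaf $(z;P,N)$ by $z+P$, and repeat. This process stops. It yields an $R$-map from $A_p$ onto a disjoint union of copies of simple leaves, which we call the \emph{unfolding} of $A_p$. Using $z+N$ instead, one unfolds $A'_p$.

A scheme may be enlarged by adding new leaves, and by the following two moves.
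\begin{enumerate}
\item[(M1)] Decompose a simple leaf $B$ as a list of other leaves, none of which depends on $B$. We require that each point of $L\cap B$ lie in a simple term $C\subseteq B$ of the list, such that both maps send $C$ identically onto that term. The simplest instance is a \emph{subdivision} of $B$ into clopen subsets.
\item[(M2)] Decompose a compound leaf $(z;P,N)$ as $F+G_1+\dots+G_r$. Here $F$ is a list of leaves, the $G_i=(z_i;P_i,N_i)$ are new compound leaves with $\sum z_i\le z$, and
\[ z+P=F+\sum_i(z_i+P_i),\qquad z+N=F+\sum_i(z_i+N_i). \]
The two maps are given by expansion, followed by a bijection between the terms on the two sides of the corresponding equality. We require that the terms of the $z_i$ come from terms of $z$, and from the same ones in both equalities. The move is \emph{complete} if all terms of $P$ and of $N$ are sent to $F$.
\end{enumerate}
Neither move can make a leaf depend on itself.

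We say that a finite sequence of moves \emph{renews} a hereditary set $\mcW$ if two conditions hold. First, it decomposes all elements of $\mcW$ and no other old leaf. Second, the new decompositions and the new compound pairs involve only new pairs.

\subsection{Two refinement lemmas}
The first lemma plants a prescribed list in a simple leaf.

\begin{lemma}\label{l:insert}
Let $B$ be a simple leaf, and $y$ a list of other leaves, none depending on $B$. Assume that $y$ lies over $[B]$ and that $\mu(y)\le\mu(B)/5$ for all $\mu\in M$. Then $B$ can be decomposed as $B_0+y+G$, where $B_0$ is a new simple leaf and $G$ is a new compound leaf, built from new simple leaves, with $[G]=[B]$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:comparison}, choose $n$ such that $S_nt(y)\le\frac14S_n1_B$ and $S'_nt'(y)\le\frac14S'_n1_B$, and such that the nonzero values of $S_n1_B$ and $S'_n1_B$ are at least $100$. Let $W\supseteq L$ be a clopen set that meets each $R_n$-class and each $R'_n$-class at most once, and put $B_0=B\cap W$. There are an $R$-map from $A_y$ onto a set $C\subseteq B\setminus W$ and an $R'$-map from $A'_y$ onto a set $C'\subseteq B\setminus W$. Let $Z=B\setminus(W\cup C\cup C')$.

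For all $\mu\in M$ we have $\mu(B\setminus Z)\le(\frac25+\frac1{100})\mu(B)$. By Lemma \ref{l:comparison}(3), it follows that $[Z]=[B]$. By \eqref{e:sym}, $1_{C'}-1_C\in\mcN([B])$. So $G=(Z;\,C'\setminus C,\,C\setminus C')$ is a compound pair. Its blocks are $B\setminus(W\cup C)$ and $B\setminus(W\cup C')$, as required.
\end{proof}

The second lemma stacks everything along $R_n$, and leaves only small compound pairs behind.

\begin{lemma}\label{l:reduce}
Let $\mcW$ be a hereditary set of leaves, $V$ the set of its simple elements, and $\varepsilon>0$. For every large enough $n$ there is a clopen transversal $Y$ of $R_n$ with the following property. Take any fine enough clopen partition of $Y$, and regard its elements as new simple leaves, called \emph{atoms}. Then $\mcW$ can be renewed, using $R$-maps of level $n$, so that:
\begin{enumerate}
\item each $g\in\mcW$ expands as $b_g+\sum_{v\in V}y_{g,v}$, where $b_g$ is a list of atoms and $y_{g,v}$ is a list of new compound leaves with $t(y_{g,v})\le\varepsilon\bar v$;
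\item for each new compound leaf $(z;P,N)$, the lists $z$ and $P$ consist of atoms and new compound leaves.
\end{enumerate}
\end{lemma}

We identify a function on $Y$ that is constant on atoms with the corresponding combination of atoms. By (2), the value of $t$ on the expansion of $g$ is supported on $Y$. It has the same $S_n$-sum as $t(g)$, so
\begin{equation}\label{e:total}
b_g+\sum_{v\in V}t(y_{g,v})=\overline{t(g)}.
\end{equation}

\begin{proof}
For $g\in\mcW$, let $V(g)$ be the set of simple leaves in the hereditary set generated by $g$. Then $[g]=\bigcup_{v\in V(g)}[v]$. For each compound $G=(z;P,N)$ in $\mcW$, use \eqref{e:local} to write
\[ t(P)-t(N)=\sum_{v\in V(G)}d_{G,v},\qquad d_{G,v}\in\mcN([v]). \]
Fix a small $\eta\in(0,\frac14)$. Below, $C$ denotes constants that may change from line to line, but do not depend on $\eta$ or $n$.

Let $n$ exceed the levels of all $R$-maps in the scheme. Choose a clopen $W\supseteq L$ that meets each $R_n$-class at most once, and a clopen transversal $Y\supseteq W$. If $n$ is large, then by Lemma \ref{l:comparison} and \eqref{e:small} the nonzero values of each $\bar v$ are at least $1/\eta$, and
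\begin{equation}\label{e:estimates}
|\bar d_{G,v}|\le\eta\bar v,\qquad \bar v\le C\,\overline{t(z)}\qquad\text{for $G=(z;P,N)\in\mcW$ and $v\in V(G)$.}
\end{equation}
We require the functions $\bar v$, $\bar d_{G,v}$ and $1_{v\cap W}$ to be constant on atoms. Put $m_v=\lfloor\eta\bar v\rfloor$. Then $\eta\bar v/2\le m_v\le\eta\bar v$, and $[m_v]=[v]$.

We treat each element of $\mcW$ after those it depends on. We shall obtain $t(y_{g,v})\le C\eta\bar v$, with $y_{g,v}=0$ for $v\notin V(g)$. Each new compound leaf will carry a single index $v$, and will occur only in lists $y_{g,v}$ with that index. Taking $\eta$ small then finishes the proof.

\emph{Simple leaves.} Let $v\in V$ and $b_v=\bar v-2m_v$. There is an $R$-map of level $n$ from $v$ onto the block of the list $b_v+m_v+m_v$, which sends $v\cap W$ identically to terms of $b_v$.

On the other side, note that $[v\setminus W]=[v]$. For $\mu\in M$ with $\mu(v)<\infty$ we have
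\[ \mu(b_v+m_v-1_{v\cap W})=\mu(v\setminus W)-\mu(m_v)\le(1-\eta/2)\,\mu(v\setminus W). \]
Apply Lemma \ref{l:comparison}(3) to $R'$. It gives an $R'$-map from the block of $b_v+m_v$ onto a subset of $v$, which is the identity on the same terms that make up $v\cap W$. Let $D_v$ be the complement of its image in $v$. Then
\[ m_v-1_{D_v}=\bigl(1_v-1_{D_v}-(\bar v-m_v)\bigr)+(\bar v-1_v)\in\mcN([v]). \]
So $y_{v,v}=(m_v;m_v,D_v)$ is a compound pair, with $t(y_{v,v})=2m_v$. We decompose $v$ as $b_v+y_{v,v}$.

\emph{Compound leaves.} Let $G=(z;P,N)$, and assume that the leaves it depends on have been treated. Extend the notations $b_g$ and $y_{g,v}$ linearly in $g$. For $v\in V(G)$ put
\[ c_v=\bar d_{G,v}-t(y_{P-N,v}),\qquad \delta_v=y_{P-N,v}+c_v, \]
where $c_v$ is viewed as a combination of atoms. By \eqref{e:total}, $\sum_v\delta_v$ is the expansion of $P-N$. Moreover $|c_v|\le C\eta\bar v$, the combination $\delta_v$ lies over $[v]$, and $t(\delta_v)=\bar d_{G,v}\in\mcN([v])$. Hence $G_v=(m_v;\delta_v^+,\delta_v^-)$ is a compound pair, with $t(G_v)\le C\eta\bar v$. We give it the index $v$.

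If $\eta$ is small, \eqref{e:total} and \eqref{e:estimates} give
\[ b_z\ge\overline{t(z)}-C\eta\sum_{v\in V(G)}\bar v\ge\sum_{v\in V(G)}(m_v+|c_v|). \]
The compound terms of $\sum_v\delta_v^+$ all occur in the expansion of $P$, with at least the same multiplicity. Therefore
\[ F=z+P-\sum_v(m_v+\delta_v^+)=z+N-\sum_v(m_v+\delta_v^-) \]
has nonnegative coefficients, and (M2) decomposes $G$ as $F+\sum_vG_v$. Let $b_G$ consist of the atoms in $F$. Let $y_{G,v}$ consist of $G_v$ and the terms of $F$ of index $v$. Then $t(y_{G,v})\le t(G_v)+t(y_{z+P,v})\le C\eta\bar v$.
\end{proof}

\subsection{Moving a surplus}
By \eqref{e:small}, a surplus is small compared with the main part when both are counted along $R_n$. To move it, we need it to be small leaf by leaf, compound leaves included. This is the key step.

\begin{lemma}\label{l:dominate}
Let $z$ be a list of leaves, and $\delta$ a combination of leaves lying over $[z]$, with $t(\delta)\in\mcN([z])$. Then the hereditary set $\mcW$ generated by the leaves of $z$ and $\delta$ can be renewed so that, after expansion, $z\ge2|\delta|$.
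\end{lemma}

\begin{proof}
We first set aside some simple leaves that occur in $z$ but cancel in $\delta$. We then make $\delta$ very small, and plant copies of its terms in the leaves that were set aside.

Let $V$ be the set of simple elements of $\mcW$, so that $[z]=\bigcup_{v\in V}[v]$. For $g\in\mcW$, let $u(g)\in\N^V$ count the copies of each simple leaf in the unfolding of $A_g$, and extend $u$ linearly. Let $\Delta\subseteq\Z^V$ consist of $u(\delta)$ and of the vectors $u(P)-u(N)$, one for each compound element of $\mcW$ with surpluses $P,N$. For every $c\in\Delta$ we have $\sum_vc_v1_v\in\mcN([z])$.

\emph{Step 1.} Consider an $R_n$-class that meets some $v\in V$, and let $a\in\N^V$ count its points in each $v$. We claim that, if $n$ is large, then for every such class there is $\ell\in\N^V$ with
\begin{equation}\label{e:form}
5\ell\le a,\qquad \ell\cdot u(z)>0,\qquad \ell\cdot c=0\quad\text{for all }c\in\Delta.
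\end{equation}
Otherwise take a sequence of counterexamples, with $n\to\infty$, along which $a/\|a\|_1$ converges to a vector $p$. Lemma \ref{l:comparison} gives $\|a\|_1\to\infty$ and $p\cdot u(z)>0$. By \eqref{e:small}, $p$ is orthogonal to $\Delta$. Rational points are dense in a rational subspace, so there is $\ell\in\N^V$ orthogonal to $\Delta$ with the same support as $p$. This $\ell$ satisfies \eqref{e:form} far enough along the sequence, a contradiction.

Fix such an $n$ and a clopen transversal of $R_n$. Cut the part of the transversal where $a\ne0$ into clopen sets $Q_1,\dots,Q_r$ on which $a$ is constant, and let $\ell_j$ satisfy \eqref{e:form} on $Q_j$. Then $[z]=\bigcup_j[Q_j]$. Add the $Q_j$ to the scheme as new simple leaves.

\emph{Step 2.} We renew $\mcW$ so that each $g\in\mcW$ expands as
\begin{equation}\label{e:aside}
\sum_j\bigl(\ell_j\cdot u(g)\bigr)Q_j+\tilde g,
\end{equation}
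where $[\tilde g]=[g]$, and no term of $\tilde g$ is equal to, or depends on, any $Q_j$.

For $v\in V$ this is Lemma \ref{l:insert}, applied to the list $\sum_j\ell_j(v)Q_j$. Its hypotheses follow from the first inequality in \eqref{e:form}. Now let $G=(w;P,N)$ be compound, and assume that the leaves it depends on have been treated. By \eqref{e:form}, each $Q_j$ occurs equally often in $P$ and in $N$. So we may apply (M2) with a single new leaf $\tilde G=(\tilde w;\tilde P,\tilde N)$, sending all copies of the $Q_j$ to $F$.

After this step every $Q_j$ occurs in $z$. No term of $\delta$ is equal to, or depends on, any $Q_j$.

\emph{Step 3.} Subdivide the simple leaves in the hereditary set generated by the terms of $\delta$, so that each resulting leaf $v$ is contained in some $[Q_{j(v)}]$. Apply Lemma \ref{l:reduce} to the hereditary set now generated by $\delta$, with a small $\varepsilon$, a large $n$, and atoms on which the $\bar Q_j$ are constant. The leaves $Q_j$ are not affected.

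We may assume that $\bar v\le C\bar Q_{j(v)}$ and, by \eqref{e:small}, that $|\overline{t(\delta)}|\le\varepsilon\sum_j\bar Q_j$. Here $C$ does not depend on $\varepsilon$ or $n$. In the expansion of $\delta$, the compound terms of index $v$ contribute at most $C\varepsilon\bar Q_{j(v)}$ to $t(|\delta|)$. By \eqref{e:total}, the atoms contribute at most $C\varepsilon\sum_j\bar Q_j$. Assign each compound term of index $v$ to $j(v)$, and each atom to a $j$ for which $\bar Q_j$ is largest on that atom. For small enough $\varepsilon$ we obtain
\[ |\delta|=\sum_jy_j,\qquad t(y_j)\le\tfrac1{10}\bar Q_j. \]

\emph{Step 4.} Apply Lemma \ref{l:insert} to each $Q_j$, with the list $2y_j$. This does not change the expansion of $\delta$. Since every $Q_j$ occurred in $z$, we now have $z\ge2\sum_jy_j=2|\delta|$.
\end{proof}

\begin{lemma}\label{l:complete}
Let $G=(z;P,N)$ be a compound leaf. The hereditary set generated by $G$ can be renewed by a sequence of moves that ends with a complete decomposition of $G$. Moreover, each resulting piece of $A_G$ (respectively $A'_G$) lies within a single term of the list $z+P$ (respectively $z+N$), as expanded before these moves.
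\end{lemma}

\begin{proof}
Let $q_1,\dots,q_r$ be the terms of $z$, so that $[z]=\bigcup_i[q_i]$. Subdivide the simple leaves on which $G$ depends so that each lies in some $[q_i]$. Then apply Lemma \ref{l:reduce} to the set of all leaves on which $G$ depends. Now each term of $P$ and $N$ lies over some $[q_i]$, so we can write $P-N=\sum_i\delta^0_i$ with $\delta_i^0$ lying over $[q_i]$.

By \eqref{e:local}, $t(P-N)=\sum_id_i$ with $d_i\in\mcN([q_i])$. The functions $c_i=d_i-t(\delta_i^0)$ are supported in $[q_i]$ and have sum zero. Take a clopen partition of $X$ on which they are all constant, add its elements as new simple leaves, and view each $c_i$ as a combination of these. Then $\delta_i=\delta_i^0+c_i$ lies over $[q_i]$, and
\[ \sum_i\delta_i=P-N,\qquad t(\delta_i)\in\mcN([q_i]). \]

Apply Lemma \ref{l:dominate} to $q_i$ and $\delta_i$, for $i=1,\dots,r$ in turn. Its hypotheses and its conclusion are stable under expansion, so in the end $q_i\ge2|\delta_i|$ for all $i$. Write
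\[ q_i=z_i+\delta_i^++\delta_i^-. \]
Then $2z_i\ge q_i$, so $[z_i]=[q_i]$ and $G_i=(z_i;\delta_i^+,\delta_i^-)$ is a compound pair. We have
\[ F=P+\sum_i\delta_i^-=N+\sum_i\delta_i^+. \]
Decompose $G$ as $F+\sum_iG_i$. On both sides we take all terms of $G_i$ from $q_i$, and we send $P$ and $N$ to $F$. This move is complete, and the pieces are as stated.
\end{proof}

\subsection{Proof of Theorem \ref{t:AF}}
Start with the scheme whose only pair is the simple pair $X$. Fix a compatible metric on each block as it is created. For $k=1,2,\dots$, perform the following three operations.
\begin{enumerate}
\item[(a)] Apply Lemma \ref{l:reduce} to the set of all leaves, with $n\ge k$ larger than the levels of all $R$-maps used so far.
\item[(b)] Do the same with the roles of $R$ and $R'$ exchanged.
\item[(c)] Subdivide all simple leaves so finely that, for each pair $p$ existing at the start of (c), unfolding cuts $A_p$ and $A'_p$ into sets of diameter less than $1/k$. Then apply Lemma \ref{l:complete} to each compound leaf existing at the start of (c), treating each one after those it depends on.
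\end{enumerate}
In (c), the definition of renewal ensures that no compound leaf is decomposed before its turn. So each compound leaf existing at the start of (c) receives a complete decomposition. By induction and the last assertion of Lemma \ref{l:complete}, each of its pieces lies in one of the small sets just mentioned. Hence, at the end of (c), all pieces of all pairs existing at its start have diameter less than $1/k$.

For every pair $p$ we have thus built two matching sequences of finer and finer clopen partitions, of $A_p$ and of $A'_p$, with mesh tending to $0$. They define a homeomorphism $h_p\colon A_p\to A'_p$. For a list $y$, let $h_y\colon A_y\to A'_y$ be the union of the maps attached to its terms. We claim that $h=h_X$ is the homeomorphism we want. It fixes $L$ pointwise: by (M1), a point of $L$ stays at every stage in a simple piece that is the same subset of $X$ on both sides.

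For points $x,y$ of arbitrary blocks, write $x\equiv y$ if $\pi(x)\mathrel{R'}\pi(y)$. Decompositions use $R'$-maps on the primed side. Therefore:
\begin{equation}\label{e:compatible}
\text{if expansion carries $x\in A_p$ to $y\in A_q$, then $h_p(x)\equiv h_q(y)$.}
\end{equation}
The point of the whole construction is that the same holds for the other step of unfolding.

\begin{lemma}\label{l:link}
For every compound pair $G=(z;P,N)$ and every $x\in A_G=A_{z+P}$, we have $h_G(x)\equiv h_{z+P}(x)$.
\end{lemma}

\begin{proof}
When $G$ is decomposed, $x$ is carried either into a term of $F$ or into one of the $G_i$. In the latter case we follow it through the decomposition of that pair, and so on. Because of the form of (M2), the point we reach is always the one to which $x$ is carried by the expansion of $z+P$.

Suppose that $x$ is eventually carried to a point $y$ in a term $q$ of some list $F$. Then, by \eqref{e:compatible}, both $h_G(x)$ and $h_{z+P}(x)$ are equivalent to $h_q(y)$.

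Otherwise $x$ passes through an infinite sequence of compound pairs $G=G^0,G^1,\dots$, infinitely many of which are decomposed completely. A point outside the main part of $G^k$ cannot enter the main part of $G^{k+1}$, and is sent to $F$ at the latest by the next complete move. So $x$ lies in the main part of $G^k$ for every $k$.

Let $x'=h_z(x)$, a point of $A'_z\subseteq A'_G$. The expansions of $z$ carry $x$ and $x'$ into matching terms, and (M2) uses the same terms for the main parts on both sides. So $x'$ passes through the same pieces $G^0,G^1,\dots$ as $x$. Hence $h_G(x)=x'=h_{z+P}(x)$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:AF}]
Assume that $x\mathrel{R}y$. Choose $k$ with $x\mathrel{R_k}y$, and look at the scheme just after operation (a) of round $k$. All its $R$-maps have level $n$. By Lemma \ref{l:reduce}, unfolding $X$ carries each point into an atom. So both $x$ and $y$ are carried to the unique point $w$ of $Y$ in their $R_n$-class, inside the unique atom $B$ that contains $w$. An unfolding consists of finitely many steps, and \eqref{e:compatible} or Lemma \ref{l:link} applies to each. Therefore $h(x)\equiv h_B(w)\equiv h(y)$, that is, $h(x)\mathrel{R'}h(y)$.

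The converse follows from the same argument, applied to the maps $h_p^{-1}$ and to operation (b).
\end{proof}

\section{Homeomorphisms without discrete orbits}\label{s:homeo}

We can now prove the main theorem.

\begin{theorem}\label{t:main}
Let $\varphi,\psi\in\Homeo(X)$ have no discrete orbit. They are orbit equivalent if and only if $g_*M_\varphi=M_\psi$ for some $g\in\Homeo(X)$.
\end{theorem}

One direction is Lemma \ref{l:contents}. For the other, after conjugating $\varphi$ we may assume that $M_\varphi=M_\psi$. Then $\varphi$ and $\psi$ have the same open invariant sets, and hence the same minimal sets. Call an open set \emph{full} if it meets every minimal set, or equivalently every orbit. As in \cite{HPS,Med}, we obtain AF relations by cutting orbits along a closed set. We arrange that one cut serves for both homeomorphisms.

\begin{lemma}\label{l:cut}
After replacing $\psi$ by a conjugate with the same invariant contents, there is a decreasing sequence of full clopen sets $U_n$ whose intersection $T$ has the following properties.
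\begin{enumerate}
\item $\varphi=\psi$ on $T$.
\item $T$ meets each $\varphi$-orbit and each $\psi$-orbit at most once.
\item Each point of $T$ is forward and backward recurrent, for both $\varphi$ and $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, every full open set contains a full clopen set $A$. Let $\theta$ be an aperiodic homeomorphism that preserves each open $\varphi$-invariant set, and let $n\ge1$. Then $A$ contains a full clopen set $U$ that is disjoint from $\theta U,\dots,\theta^nU$. To see this, cover $A$ by finitely many clopen subsets with this disjointness property. Go through them in turn, keeping those points that are not within $n$ steps of a point kept before. Every point of $A$ is then in the $\theta$-orbit of a kept point.

Apply this in succession to $\varphi$, $\psi$ and $\psi^{-1}\varphi\psi$. We get a full clopen set $U_0$ that is disjoint from $\varphi^iU_0$ for $1\le i\le3$ and from $\psi U_0$, and such that $\psi U_0\cap\varphi\psi U_0=\emptyset$. For $x\in U_0$, let $\gamma(x)=\varphi^2x$ if this point is not in $\psi U_0$, and $\gamma(x)=\varphi^3x$ otherwise. Then $\gamma$ is a homeomorphism onto a clopen set disjoint from $U_0\cup\varphi U_0\cup\psi U_0$.

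Let $\sigma_1$ be the involution that exchanges $\varphi x$ and $\gamma(x)$ for $x\in U_0$ and fixes all other points. Define $\sigma_2$ in the same way with $\psi$ in place of $\varphi$, and put $\kappa=\sigma_2\sigma_1$. Then $\kappa$ preserves each element of $M_\varphi$, fixes $U_0$ pointwise, and satisfies $\kappa\varphi=\psi$ on $U_0$. Replacing $\psi$ by $\kappa^{-1}\psi\kappa$, we get $\varphi=\psi$ on $U_0$.

Let $O_n$ be the set of points that return to within distance less than $1/n$ of themselves under some positive power of each of $\varphi^{\pm1},\psi^{\pm1}$. It is open and contains every minimal set, so $U_{n-1}\cap O_n$ is full. Choose a full clopen set $U_n\subseteq U_{n-1}\cap O_n$ that is disjoint from $\varphi^iU_n$ and $\psi^iU_n$ for $1\le i\le n$. The three properties follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $R_n$ be the equivalence relation generated by the pairs $(x,\varphi x)$ with $x\notin U_n$. Its classes are the orbit segments running through the columns of the Kakutani--Rokhlin partition with top $U_n$. So $R=\bigcup_nR_n$ is an AF relation. Its classes are the $\varphi$-orbits that miss $T$, together with the half-orbits $\{\varphi^it\colon i\le0\}$ and $\{\varphi^it\colon i\ge1\}$ for $t\in T$. By Lemma \ref{l:cut}(3), each half-orbit is nondiscrete and is dense in the whole orbit. Hence $R$ has no discrete class, and the $R$-saturation of an open set is $\varphi$-invariant.

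Clearly $M_\varphi\subseteq M_R$. Conversely, let $\mu\in M_R$ and let $A$ be clopen. Since $[A]=[\varphi A]$, Lemma \ref{l:comparison}(1) shows that $\mu(A)$ and $\mu(\varphi A)$ are both finite or both infinite. The function $f=1_{\varphi A}-1_A$ satisfies $|S_nf|\le1$, because its sums along orbit segments telescope. By parts (1) and (2) of Lemma \ref{l:comparison}, for every $\varepsilon>0$ we have $|S_nf|\le\varepsilon S_n1_A$ when $n$ is large. Thus $\mu(\varphi A)=\mu(A)$, and $M_R=M_\varphi$.

Define $R'$ from $\psi$ in the same way, so that $M_{R'}=M_\psi=M_R$. The closed set $L=T\cup\varphi T=T\cup\psi T$ meets each $R$-class and each $R'$-class at most once. Theorem \ref{t:AF} provides a homeomorphism $h$ that carries $R$ onto $R'$ and fixes $L$ pointwise. The orbit relations of $\varphi$ and $\psi$ are generated by $R$ and $R'$ respectively, together with the same pairs $(t,\varphi t)$, $t\in T$. These pairs are fixed by $h$, so $h$ is an orbit equivalence.
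\end{proof}

\begin{corollary}
Assume that all orbit closures of $\varphi$ and of $\psi$ are infinite minimal sets. Then $\varphi$ and $\psi$ are orbit equivalent if and only if $g_*K_\varphi=K_\psi$ for some $g\in\Homeo(X)$.
\end{corollary}

\begin{proof}
We show that two clopen sets $A,B$ that agree under all elements of $K_\varphi$ agree under every $\varphi$-invariant Borel measure $\nu$. Applied to $B=\psi A$, and then with the roles exchanged, this shows that $K_\varphi=K_\psi$ implies $M_\varphi=M_\psi$. The corollary then follows from Theorem \ref{t:main}.

Each minimal set is the support of an element of $K_\varphi$, so it meets $A$ if and only if it meets $B$. Let $X_n$ be the set of points in whose orbit every segment of length $n$ meets both $A$ and $B$. These closed invariant sets increase with $n$ and cover $A\cup B$. If $\nu(A)$ or $\nu(B)$ is finite, then so is $\nu(X_n)$, and hence $\nu(A\cap X_n)=\nu(B\cap X_n)$. Let $n$ tend to infinity.
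\end{proof}

In general, infinite measures cannot be left out.

\begin{example}\label{ex:infinite}
Let $q\in\{2,3\}$, and consider the stationary ordered Bratteli diagram of the substitution $a\mapsto aaa$, $b\mapsto ab^qa$. It has a unique minimal path and a unique maximal path. Its Vershik map $\varphi_q$ has no discrete orbit, since every edge below the first level has a parallel edge. The paths that stay at $a$ form the only minimal set $Z_q$, a nowhere dense copy of the triadic odometer.

The complement of $Z_q$ carries a unique invariant Radon measure up to scaling. It gives mass $q^{-n}$ to each cylinder ending at $b$ at level $n$, and it is infinite because $q\le3$. So both systems are uniquely ergodic. The natural map $Z_2\to Z_3$ extends to a homeomorphism of the path spaces \cite{KR}, which matches their probability measures.

Yet $\varphi_2$ and $\varphi_3$ are not orbit equivalent. Indeed, the values of the infinite measure on compact open sets generate a group isomorphic to $\Z[1/q]$. Note also that removing a small cylinder ending at $b$ does not change the mass of the whole space under any invariant measure. This is the failure of cancellation mentioned in the introduction.
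\end{example}

\section{Borel complexity of orbit equivalence}\label{s:borel}

For $\varphi\in\Homeo(X)$ and clopen sets $A,B$, write $A\approx_\varphi B$ if $\mu(A)=\mu(B)$ for all $\mu\in M_\varphi$. Let $\mathfrak A_\varphi$ be the countable Boolean algebra $\Clopen(X)$, expanded by the relation $\approx_\varphi$.

\begin{theorem}
The map $\varphi\mapsto\mathfrak A_\varphi$ is Borel. Two homeomorphisms $\varphi,\psi$ with no discrete orbit are orbit equivalent if and only if $\mathfrak A_\varphi\cong\mathfrak A_\psi$. Consequently, on any Borel set of such homeomorphisms that contains the minimal ones, orbit equivalence is Borel bireducible with $E_{S_\infty}$.
\end{theorem}

\begin{proof}
By Lemma \ref{l:contents}, the set of pairs $(\varphi,\mu)$ with $\mu\in M_\varphi$ is closed in $\Homeo(X)\times[0,\infty]^{\Clopen(X)}$. For fixed $A,B$, the condition $\mu(A)\ne\mu(B)$ is $F_\sigma$. The second factor is compact, so $\{\varphi\colon A\not\approx_\varphi B\}$ is $F_\sigma$ too. This proves the first assertion.

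A content belongs to $M_\varphi$ exactly when it is constant on each $\approx_\varphi$-class. So $\approx_\varphi$ and $M_\varphi$ determine each other. By Stone duality, isomorphisms from $\mathfrak A_\varphi$ to $\mathfrak A_\psi$ therefore correspond to homeomorphisms $g$ with $g_*M_\varphi=M_\psi$. The second assertion is now Theorem \ref{t:main}.

Isomorphism of countable structures is induced by a Borel action of $S_\infty$, which gives the upper bound in the last assertion. The lower bound is Melleray's theorem \cite{Mel}, recalled in the introduction.
\end{proof}

The absence of discrete orbits enters the proof of Theorem \ref{t:AF} through Lemma \ref{l:comparison}(2), which lets us make compound pairs as small as we wish. When an orbit meets a clopen set only finitely often, a discrepancy may have to be absorbed at one of these finitely many points. There is then no room for the copies planted in Lemma \ref{l:dominate}.

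\begin{question*}
Does Theorem \ref{t:main} hold for all aperiodic homeomorphisms of the Cantor space, or even for all homeomorphisms?
\end{question*}

\end{document}
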